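# Howe duality, commuting matrices, and three conjectures of Catalan type

Claude

*Autonomous unpublished manuscript*

**Abstract.** In a stable range, we identify the multiplicity spaces of local Weyl modules for $\mathfrak{gl}_r$, in any number of variables, with spaces of functions on commuting triangular matrices. This disproves the Feigin–Loktev conjecture. Guided by the same picture, we disprove Neguț's positivity conjecture for generalized $q,t$-Catalan numbers, and hence the convex-curve Schur positivity conjecture of Blasiak, Haiman, Morse, Pun and Seelinger. We also disprove the Bergeron–Préville-Ratelle conjecture on higher trivariate diagonal harmonics.

## 1. Results and previous work

### 1.1. Local Weyl modules

Let $A$ be a finitely generated commutative $\mathbb C$-algebra with a maximal ideal $\mathfrak m$, and let $\mathfrak g=\mathfrak{gl}_r$. Let $\xi=(\xi_1\ge\dots\ge\xi_r\ge0)$ be a partition. The *local Weyl module* $W_A(\xi)$ is the largest finite-dimensional $\mathfrak g\otimes A$-module generated by a vector $v$ of weight $\xi$ with
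$$(E_{pp'}\otimes A)v=0\quad(p<p'),\qquad (E_{pp}\otimes\mathfrak m)v=0;$$
see [FL, CFK].

Put $n=\xi_1$, let $b=\xi^t\in\mathbb N^n$ be the transposed partition, and let $m_j=\#\{p:\xi_p=j\}$. Let $Q_+$ be the monoid generated by the simple roots $\alpha_i=\epsilon_i-\epsilon_{i+1}$ of $\mathfrak{gl}_n$. For $\beta=\sum\beta_i\alpha_i$, write $|\beta|=\sum\beta_i$, and set $\beta_i=0$ outside $1\le i<n$.

For $A=\mathbb C[x]$ these modules were determined in [CL]. For $A=\mathbb C[x,y]$, Feigin and Loktev constructed a quotient of $W_A(\xi)$ isomorphic over $\mathfrak g$ to
$$\mathsf P(\xi)=\bigoplus_{a\in\mathbb N^n,\ a-b\in Q_+}\Lambda^{a_1}\mathbb C^r\otimes\dots\otimes\Lambda^{a_n}\mathbb C^r .$$
They conjectured in 2003 that this quotient is all of $W_A(\xi)$ [FL, Conjecture 1]. They proved it for $\xi=(n,s,\dots,s)$, using Haiman's theorem [H].

Let $R$ be the commutative algebra generated by symbols $P_{kl}$, for $1\le k<l\le n$, linear in $P\in\mathfrak m$, with relations
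$$(PQ)_{kl}=\sum_{k<j<l}P_{kj}Q_{jl}.\tag{1}$$
Give $P_{kl}$ weight $\epsilon_k-\epsilon_l$. For $A=\mathbb C[x_1,\dots,x_d]$, this is the coordinate ring of the scheme of $d$ commuting strictly upper triangular $n\times n$ matrices.

**Theorem 1.** *Let $\beta\in Q_+$, $\mu=b+\beta$ and $\eta=\mu^t$. Let $V_\eta$ be the irreducible $\mathfrak g$-module of highest weight $\eta$.*

*(a) If $m_j\ge\beta_{j-1}+\beta_{j+1}$ for $0\le j\le n$, there is a surjection $\operatorname{Hom}_{\mathfrak g}(V_\eta,W_A(\xi))\to R_\beta$.*

*(b) If $m_j\ge4|\beta|$ for $0\le j\le n$, it is an isomorphism.*

The hypothesis in (a) gives $\mu_1\le r$, $\mu_n\ge0$ and $\mu_j-\mu_{j+1}\ge2\beta_j$, so $\eta$ is defined.

**Theorem 2.** *The Feigin–Loktev conjecture is false for $\mathfrak{gl}_{14}$ and*
$$\xi^0=(6,5,4,4,4,4,3,3,2,2,2,2,1,0).$$
*More generally, it is false whenever $\xi$ contains some $\xi^0+(s,\dots,s)$, $s\ge0$, as a subsequence. For $\xi_1\le5$, it predicts the correct multiplicities in the range of Theorem 1(b).*

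Taking $s=1$ shows that the conjecture fails for a proportion at least $p(N-56)/p(N)\to1$ of the partitions of $N$.

### 1.2. Generalized $q,t$-Catalan numbers

For a standard Young tableau $T$ with $n$ boxes, put $z_j=q^{c-1}t^{c'-1}$ if $j$ lies in column $c$ and row $c'$. Following [GHSR], define
$$f(a)=\sum_T z_1^{a_1}\cdots z_n^{a_n}\operatorname{wt}(T),$$
$$\operatorname{wt}(T)=\prod_{j=2}^n\frac1{(1-z_j^{-1})(1-qtz_{j-1}/z_j)}\prod_{i<j}\frac{(1-z_i/z_j)(1-qtz_i/z_j)}{(1-qz_i/z_j)(1-tz_i/z_j)},\tag{2}$$
where vanishing factors are omitted. For $a\in\mathbb N^n$ one has $f(a)\in\mathbb Z[q,t]$ [GHSR].

Neguț conjectured that $f(a)\in\mathbb N[q,t]$ whenever $a_1\ge\dots\ge a_n\ge0$ [GHSR, Conjecture 1.3]. This is known for $n\le4$ [GHSR]. Positivity is also known when $a$ comes from the highest lattice path under a straight line [M, BHMPS].

Conjecture 7.1.1 of [BHMPS] asserts Schur positivity for the highest path under any convex curve. As shown in [BHMPS, §7.2], it implies Neguț's conjecture. Galashin and Lam [GL] conjectured a further extension. For recent work on these questions see [PL].

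**Theorem 3.** *(a) For every $k\ge19$, the polynomial $f(7k,6k,5k,4k,3k,2k,k)$ has a negative coefficient. For $k=19$, its coefficients of total degree $610$ sum to $-4{,}920{,}510$.*

*(b) For every $n\ge7$ and all integers $a_1>\dots>a_n>0$, the polynomial $f(ka)$ has a negative coefficient for all large $k$.*

*In particular, Neguț's conjecture and its extensions in [BHMPS] and [GL] are false.*

### 1.3. Trivariate harmonics

In $\mathbb C[x,y,z]^{\otimes n}$, let $J$ be the ideal generated by the $S_n$-alternants, and let $I$ be the ideal generated by the invariants without constant term. Put
$$\mathcal H_n^{(m)}=(J^{m-1}/IJ^{m-1})\otimes\mathrm{sgn}^{m-1}.$$
Bergeron and Préville-Ratelle [BPR] conjectured that its dimension and its sign multiplicity are, respectively,
$$(m+1)^n(mn+1)^{n-2}\qquad\text{and}\qquad\frac{m+1}{n(mn+1)}\binom{(m+1)^2n+m}{n-1}.\tag{3}$$
They computed the modules for $n\le3$. The second number counts the intervals of the $m$-Tamari lattice [BFP]. Their character formula, which refines (3), is still stated as a conjecture in [C+].

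**Theorem 4.** *For $n\ge64$, the sign multiplicity of $\mathcal H_n^{(m)}$ is at least $\binom{m+2n+2}{2n+2}$. Both numbers in (3) are $O(m^{2n-2})$, so both formulas fail for all large $m$.*

We do not decide Neguț's conjecture for $n=5,6$, nor Haiman's original case $m=1$ of (3).

### 1.4. Method and credit

Etingof, Krylov, Losev and Simental [EKLS], building on [CEE], compute $GL_r$-characters by coupling an equivariant $D$-module on $n\times n$ matrices to the symmetric algebra of $\mathbb C^n\otimes\mathbb C^{r*}$. The matrix variables act through $\mathbb C^n$, and duality extracts the $GL_r$-multiplicities.

We use the classical, fermionic form of their construction: the $D$-module becomes $R$, and the symmetric algebra becomes an exterior algebra. This proves Theorems 1 and 2. Exterior algebras with particular matrices were applied to Weyl modules in [FL] and, in one variable, in [CHNT]. Here we use the universal commuting tuple.

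Theorem 4 uses the case $r=1$ of the construction. It also draws on the link between alternants and smoothable schemes [ES], and on a dimension count in the style of [I].

Theorem 3 was suggested by the Koszul complex of §3, but its proof is a direct and independent calculation. The excess dimension behind Theorems 2 and 3 is known, for commuting varieties [GR] and for flag Hilbert schemes [GNR].

## 2. Proof of Theorem 1

Write $W=W_A(\xi)$ and $V=\mathbb C^r$. We first note that
$$(E_{pp'}\otimes P)v=0\qquad\text{if }P\in\mathfrak m\text{ and }\xi_{p'}-\xi_p\le1.\tag{4}$$
For $p\le p'$ this is a defining relation. For $p>p'$ the vector is killed by $E_{p'p}$ and has weight $\xi_{p'}-\xi_p-2<0$ for the corresponding $\mathfrak{sl}_2$, so it is zero.

### 2.1. The exterior algebra

Let $\Lambda=\Lambda(V\otimes\mathbb C^n)$. View its monomials as sets of particles in an $r\times n$ grid. If $F_{kl}$ denotes a matrix unit of $\mathfrak{gl}_n$, then $E_{pp'}\otimes F_{kl}$ moves a particle from $(p',l)$ to $(p,k)$.

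Let $u_\nu$ be the monomial in which row $p$ occupies its first $\nu_p$ sites. Realize $V_\xi$ and $V_\eta$ as the $\mathfrak g$-submodules generated by the highest weight vectors $u_\xi$ and $u_\eta$. If $\nu$ is a permutation of $\eta$, then $(V_\eta)_\nu=\mathbb Cu_\nu$. Since $\mathfrak g$ preserves column sums, we may fix a $\mathfrak g$-projection $\pi:\Lambda\to V_\eta$ that kills all monomials whose column sums differ from $\mu$.

A *type* of length $c$ is a sequence $\mathbf t=((k_s,l_s))_{s=1}^c$ in $\{1,\dots,n\}^2$ with $\sum_s(\epsilon_{k_s}-\epsilon_{l_s})=\beta$. A *placement* of $\mathbf t$ is a choice of $2c$ distinct rows $p_s,p'_s$ with
$$\xi_{p_s}=k_s-1,\qquad\xi_{p'_s}=l_s.$$
For a placement, set
$$u=\prod_s(E_{p_sp'_s}\otimes F_{k_sl_s})\,u_\xi .$$
Then $u=\pm u_\nu$ for some $\nu$. Its column sums are $\mu$, so $\nu$ is a permutation of $\eta$.

For any matrices $Z^{(s)}$ over a commutative $\mathbb C$-algebra,
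$$\pi\prod_s(E_{p_sp'_s}\otimes Z^{(s)})\,u_\xi=\Big(\prod_sZ^{(s)}_{k_sl_s}\Big)u.\tag{5}$$
Indeed, an entry $(k'_s,l'_s)$ of $Z^{(s)}$ contributes only if $k'_s\ge k_s$ and $l'_s\le l_s$. Column sums equal to $\mu$ force $\sum(l'_s-k'_s)=\sum(l_s-k_s)$, so all these inequalities are equalities.

### 2.2. Part (a)

By (1), the map $P\mapsto(P_{kl})$ extends to a unital homomorphism $A\to\operatorname{Mat}_n(R)$. Hence $\mathfrak g\otimes A$ acts on $R\otimes\Lambda$.

The vector $u_\xi$ satisfies the defining relations of $v$. It generates a finite-dimensional module, because $\mathfrak m^n$ maps to zero and $\mathfrak g\otimes\mathfrak m$ moves particles strictly to the left. We obtain a map
$$W\longrightarrow R\otimes\Lambda\xrightarrow{\ \pi\ }R\otimes V_\eta .$$
Comparing column sums shows that its image lies in $R_\beta\otimes V_\eta$.

Let $M=\operatorname{Hom}_{\mathfrak g}(V_\eta,W)$, and let $\operatorname{pr}:W\to M\otimes V_\eta$ be the isotypic projection. The map above equals $(\Phi\otimes1)\operatorname{pr}$ for a linear map $\Phi:M\to R_\beta$.

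Let $S$ be the symmetric algebra on the symbols $P_{kl}$, before imposing (1). Take a monomial $\omega=\prod_s(P_s)_{k_sl_s}$ of weight $\beta$. At most $\beta_{j+1}$ of its factors have $k_s=j+1$, and at most $\beta_{j-1}$ have $l_s=j$. So its type has a placement. Define $\Psi(\omega)\in M$ by
$$w=\prod_s(E_{p_sp'_s}\otimes P_s)\,v,\qquad\operatorname{pr}(w)=\Psi(\omega)\otimes u.\tag{6}$$
This makes sense because $w$ has weight $\nu$.

Two placements differ by a permutation matrix stabilizing $\xi$, and such a matrix multiplies $v$ and $u_\xi$ by the same scalar. Also, the factors in (6) commute. Thus $\Psi:S_\beta\to M$ is a well-defined linear map.

By (5), $\Phi\Psi$ is the quotient map $S_\beta\to R_\beta$. This proves (a). For (b), assume $m_j\ge4|\beta|$. It suffices to show that $\Psi$ respects (1) and is surjective.

### 2.3. $\Psi$ respects the relations

Place a monomial $\omega\,(PQ)_{kl}$ of weight $\beta$, using rows $p,p'$ for the last factor. Let $w$ and $u$ be the resulting vectors, and let $D$ be the operator in (6) coming from $\omega$. Choose unused rows $a_j$ with $\xi_{a_j}=j$ for $k\le j<l$, and put
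$$C_j=D\,(E_{pa_j}\otimes P)(E_{a_jp'}\otimes Q)\,v .$$
By (4), $C_{l-1}=0$ and $C_k=w$.

For $k<j<l$, the vector
$$w_j=D\,(E_{pa_j}\otimes P)(E_{a_{j-1}p'}\otimes Q)\,v$$
comes from a placement of $\omega P_{kj}Q_{jl}$. Since $E_{a_ja_{j-1}}$ kills $v$ and commutes with $D$, we have $E_{a_ja_{j-1}}w_j=C_j-C_{j-1}$. Therefore
$$w=-\sum_{k<j<l}E_{a_ja_{j-1}}w_j.\tag{7}$$

Let $u_j\in\Lambda$ be the vector attached to the placement defining $w_j$, and let $\bar D$ be the operator on $\Lambda$ attached to $\omega$. Then
$$E_{a_ja_{j-1}}u_j=\bar D\big[(E_{pa_j}\otimes F_{kj})(E_{a_jp'}\otimes F_{jl})-(E_{pa_{j-1}}\otimes F_{kj})(E_{a_{j-1}p'}\otimes F_{jl})\big]u_\xi.$$
The first product kills $u_\xi$, because the site $(a_j,j)$ is occupied. The second acts as the commutator $E_{pp'}\otimes F_{kl}$, because $(a_{j-1},j)$ is empty. Hence $E_{a_ja_{j-1}}u_j=-u$. Applying $\operatorname{pr}$ to (7) gives
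$$\Psi\big(\omega(PQ)_{kl}\big)=\sum_{k<j<l}\Psi(\omega P_{kj}Q_{jl}).$$

### 2.4. $\Psi$ is surjective

Suppose not. Then some nonzero $\mathfrak g$-map $\phi:W\to V_\eta$ kills all the vectors $w$ in (6). Let $\mathfrak p$ be the span of the $E_{pp'}$ with $\xi_p\ge\xi_{p'}$. By (4), $(\mathfrak p\otimes\mathfrak m)v=0$.

*Step 1: a length bound.* We have $W=U(\mathfrak n_-)U(\mathfrak g\otimes\mathfrak m)v$ and $u_\eta\notin\mathfrak n_-V_\eta$. By the PBW theorem, $\phi$ is therefore nonzero on a vector of weight $\eta$ obtained from $v$ by factors $E_{pp'}\otimes P$ with $P\in\mathfrak m$ and $\xi_{p'}>\xi_p$. There are at most $\langle\xi-\eta,\xi\rangle$ factors.

Placing a type made of $|\beta|$ simple roots gives a permutation $\nu$ of $\eta$ with $\langle\xi-\nu,\xi\rangle=2|\beta|$. The rearrangement inequality gives $\langle\xi-\eta,\xi\rangle\le2|\beta|$.

Choose $c$ minimal such that $\phi\big((g_1\otimes P_1)\cdots(g_c\otimes P_c)v\big)\ne0$ for some $g_s\in\mathfrak g$ and $P_s\in\mathfrak m$. Then $c\le2|\beta|$. Fix these $P_s$, identify $V_\xi$ with $U(\mathfrak g)v$, and define a $\mathfrak g$-map
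$$\psi:\mathfrak g^{\otimes c}\otimes V_\xi\to V_\eta,\qquad g_1\otimes\dots\otimes g_c\otimes y\mapsto\phi\Big(\prod_s(g_s\otimes P_s)\,y\Big).$$
By minimality, $\psi(g_1\otimes\dots\otimes g_c\otimes u_\xi)=0$ if some $g_s$ lies in $\mathfrak p$.

*Step 2: traceless tensors.* Let $\mathcal T\subset(V\otimes V^*)^{\otimes c}$ be the common kernel of all $c^2$ contractions. We claim that $\psi$ is nonzero on $\mathcal T\otimes V_\xi$.

Let $V'\subset V$ be spanned by the basis vectors indexed by rows of length $n$. Then $\dim V'\ge c$ and $V'\otimes V^*\subset\mathfrak p$. For generic $x_s\in V$ and $\lambda_s\in V^*$, the value $\psi\big(\bigotimes_s(x_s\otimes\lambda_s)\otimes u_\xi\big)$ is nonzero and the restrictions $\lambda_s|_{V'}$ are independent. Add vectors of $V'$ to the $x_s$ so that $\lambda_{s'}(x_s)=0$ for all $s,s'$. The value is unchanged, which proves the claim.

*Step 3: counting maps.* Embed $V_\xi$ and $V_\eta$ as summands of $V^{\otimes|\xi|}$. By the first fundamental theorem of invariant theory, every $\mathfrak g$-map $\mathcal T\otimes V_\xi\to V_\eta$ is a combination of maps that contract each $V^*$ with an input copy of $V$ and permute the remaining copies. On $\mathcal T$, only contractions with $V^{\otimes|\xi|}$ survive. So every such map is a sum of restrictions of composites
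$$V^{\otimes c}\otimes(V^{*\otimes c}\otimes V_\xi)\to V^{\otimes c}\otimes V_\kappa\to V_\eta,$$
where $\kappa$ is a partition and the first arrow is the identity on $V^{\otimes c}$.

By Pieri's rule, $\dim\operatorname{Hom}_{\mathfrak g}(\mathcal T\otimes V_\xi,V_\eta)$ is at most the number of ways to pass from $\xi$ to $\eta$ by removing $c$ boxes and then adding $c$ boxes, one at a time. Record the columns $l_s$ of the removed boxes and $k_s$ of the added boxes. This shows that the dimension is at most the number of types of length $c$.

*Step 4: conclusion.* For each type $\mathbf t$ of length $c$, define
$$\psi_{\mathbf t}(g_1\otimes\dots\otimes g_c\otimes y)=\pi\prod_s(g_s\otimes F_{k_sl_s})\,y .$$
Since $2c\le m_j$ for all $j$, the type has a placement. This gives $\tau_{\mathbf t}=\bigotimes_sE_{p_sp'_s}\in\mathcal T$. By (5), $\psi_{\mathbf t'}(\tau_{\mathbf t}\otimes u_\xi)\neq0$ exactly when $\mathbf t'=\mathbf t$.

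By Step 3, the $\psi_{\mathbf t}$ form a basis of $\operatorname{Hom}_{\mathfrak g}(\mathcal T\otimes V_\xi,V_\eta)$. By Step 2, $\psi(\tau_{\mathbf t}\otimes u_\xi)\ne0$ for some $\mathbf t$. But this value vanishes by (4) if some $k_s\ge l_s$, and by the choice of $\phi$ otherwise. This contradiction proves (b). ∎

## 3. Proof of Theorem 2

Let $A=\mathbb C[x,y]$, and assume the hypothesis of Theorem 1(a).

By skew Howe duality, the multiplicity of $V_\eta$ in $\bigotimes_j\Lambda^{a_j}V$ is the multiplicity of the weight $a$ in the irreducible $\mathfrak{gl}_n$-module of highest weight $\mu$. The relevant weights are $a=\mu-\gamma$ with $\gamma,\beta-\gamma\in Q_+$. Since $\mu_j-\mu_{j+1}\ge\gamma_j$, their multiplicities agree with those in the Verma module. Hence the multiplicity of $V_\eta$ in $\mathsf P(\xi)$ is
$$\chi(\beta)=[e^\beta]\ \prod_i\frac1{1-e^{\alpha_i}}\prod_{\alpha>0}\frac1{1-e^\alpha}.$$

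Write $[ij,kl]=x_{ij}y_{kl}-y_{ij}x_{kl}$. The ring $R$ is the quotient of $\mathbb C[x_{kl},y_{kl}]$ by the elements
$$c_{kl}=\sum_{k<j<l}[kj,jl]\qquad(l\ge k+2).$$
Let $K_\bullet$ be their Koszul complex, with $d\theta_{kl}=c_{kl}$. Its bigraded Euler characteristic is
$$\frac{\prod_{\alpha>0\text{ nonsimple}}(1-qt\,e^\alpha)}{\prod_{\alpha>0}(1-qe^\alpha)(1-te^\alpha)}.\tag{8}$$
At $q=t=1$, the coefficient of $e^\beta$ is $\chi(\beta)$. Thus the conjecture predicts the Euler characteristic of $K_\bullet$, while Theorem 1 gives $H_0(K_\bullet)=R$.

**The case $n\le5$.** The Borel subgroup $B\subset SL_n$ has finitely many orbits on the space $\mathfrak n$ of strictly upper triangular matrices (Kashin's theorem; see [GR]). So the variety of commuting pairs in $\mathfrak n\times\operatorname{Lie}B$ has dimension
$$\dim B=2\tbinom n2-\tbinom{n-1}2.$$
This bounds $\dim R$, so the $\binom{n-1}2$ elements $c_{kl}$ form a regular sequence. Hence $\dim R_\beta=\chi(\beta)$.

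**The counterexample.** Take
$$\beta=\alpha_1+\alpha_2+3\alpha_3+\alpha_4+\alpha_5.$$
The hypothesis of Theorem 1(a) reads $(m_0,\dots,m_6)\ge(1,1,4,2,4,1,1)$. It holds when $\xi$ contains $\xi^0$.

Work in weight $\beta$. The weight of every $\theta_{kl}$ contains $\alpha_2$ or $\alpha_4$, so $K_i=0$ for $i\ge3$. The elements of $K_2$ are the sums
$$\sum g_{\sigma\tau}\theta_\sigma\theta_\tau,\qquad\sigma\in\{13,14,24\},\quad\tau\in\{35,36,46\},$$
with $g_{\sigma\tau}$ in the polynomial ring $S'$ on the variables indexed by $12$, $34$ and $56$.

The elements $c_{13},c_{14},c_{24}$ are linearly independent over $S'$. Indeed, only $c_{14}$ involves $x_{24}$, and the other two are linear forms in $x_{23},y_{23}$ with determinant $\pm[12,34]\ne0$. Taking the coefficient of each $\theta_\tau$ in the differential shows that $H_2=0$ in weight $\beta$.

The Plücker identity gives
$$[12,34][23,35]=[34,35]\,c_{13}+[12,35]\,c_{24},$$
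$$[34,56][24,45]=[24,34]\,c_{46}+[24,56]\,c_{35}.$$
Since $c_{25}=[23,35]+[24,45]$, it follows that
$$[12,34][34,56]\,c_{25}\in(c_{13},c_{24},c_{35},c_{46}).$$
This yields a $1$-cycle of weight $\beta$ that involves $\theta_{25}$. No boundary of weight $\beta$ involves $\theta_{25}$, so $H_1(K_\bullet)_\beta\neq0$. By Theorem 1(a),
$$[W_A(\xi):V_\eta]\ \ge\ \dim R_\beta=\chi(\beta)+\dim H_1(K_\bullet)_\beta\ >\ [\mathsf P(\xi):V_\eta].$$
Shifting all indices by $s$ gives the general case. ∎

## 4. Proof of Theorem 3

Under $e^{\epsilon_i-\epsilon_j}\mapsto z_i/z_j$, the series (8) becomes the part of (2) that involves $q,t$ explicitly. We have seen that the underlying complex acquires odd homology. We now find negative terms in $f(a)$ itself, just above its lowest degree. The notation of this section is independent of §§2–3.

### 4.1. The lowest degrees

For a Laurent polynomial $N=\sum n_\omega\omega$, where $\omega$ runs over monomials, put $\Omega[N]=\prod_{\omega\ne1}(1-\omega)^{-n_\omega}$. Then $\operatorname{wt}(T)=\Omega[N_T]$, where
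$$N_T=\sum_{j=1}^nz_j^{-1}+qt\sum_{j=2}^n\frac{z_{j-1}}{z_j}-(1-q)(1-t)\sum_{i<j}\frac{z_i}{z_j}.$$
Substitute $(q,t)\mapsto(sq,st)$ and expand in $\mathbb Q(q,t)((s))$. The coefficient of $s^e$ in $f(a)$ is its homogeneous part $f(a)_e$ of degree $e$.

Put $d_j=\deg z_j$. Call $T$ *layered* if $(d_1,\dots,d_n)$ is an initial segment of
$$\delta=(0,1,1,2,2,2,3,3,3,3,\dots).$$
Equivalently, each antidiagonal is filled before the next is started. For weakly decreasing $a\in\mathbb N^n$, set $a_{n+1}=0$ and
$$w=\sum_ja_j\delta_j,\qquad g=\min_{1\le j\le n}(a_j-a_{j+1}).$$

**Lemma 5.** *If $T$ is not layered, then $z^a\operatorname{wt}(T)$ has $s$-adic valuation at least $w+g+1$.*

*Proof.* The valuation of $\Omega[N]$ is $\sum n_\omega(-\deg\omega)_+$, where $e_+=\max(e,0)$. In $N_T$, a pair $i<j$ with $e=d_j-d_i$ contributes
$$-e_++2(e-1)_+-(e-2)_+.$$
This is $-1$ if $e=1$ and $0$ otherwise. The second sum in $N_T$ contributes a nonnegative amount. Hence
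$$\operatorname{val}\operatorname{wt}(T)\ge\sum_j\big(d_j-\#\{i<j:d_i=d_j-1\}\big).$$
There are only $d_j$ boxes of degree $d_j-1$ in the quadrant, so each summand is nonnegative. They all vanish only if $T$ is layered. Thus $\operatorname{val}\operatorname{wt}(T)\ge1$.

Also $d_1+\dots+d_j\ge\delta_1+\dots+\delta_j$ for all $j$, strictly for some $j$. Summation by parts gives $\sum a_jd_j\ge w+g$. ∎

Now let $T$ be layered. Put $h_d=q^d+q^{d-1}t+\dots+t^d$ and $h_{-1}=0$, so that
$$(1-q)(1-t)\sum_{e<d}h_e=1-h_d+qt\,h_{d-1}.$$
Let $\Sigma$ be the sum of $z_i/z_j$ over $i<j$ with $\delta_i=\delta_j$. The identity above gives $N_T=N^0+N^1+N^2$, where $N^i$ has degree $i$ and
$$N^0=\sum_j\frac{h_{\delta_j}}{z_j}-\Sigma,\qquad N^2=-qt\sum_{\substack{i+1<j\\ \delta_i=\delta_j}}\frac{z_i}{z_j},$$
$$N^1=(q+t)\Sigma+qt\sum_{\delta_j=\delta_{j-1}+1}\frac{z_{j-1}}{z_j}-qt\sum_j\frac{h_{\delta_j-1}}{z_j}.$$

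We have $\Omega[N^0]=\prod_j\prod_\omega(1-\omega/z_j)^{-1}$, where $\omega$ runs over the monomials of $h_{\delta_j}$ not among $z_1,\dots,z_j$. Layered tableaux are obtained by ordering each full antidiagonal arbitrarily and choosing an ordered subset of the last one.

For $\gamma\in\mathbb Z^n$, let $\gamma^{(d)}$ be the sequence $(\gamma_j)_{\delta_j=d}$, padded with zeros to length $d+1$. Weyl's character formula gives
$$\sum_{T\text{ layered}}z^\gamma\,\Omega[N^0]=\prod_d\chi_{\gamma^{(d)}}(q^d,q^{d-1}t,\dots,t^d).$$
Here $\chi_\lambda$ is the Weyl character of $GL_{d+1}$, defined for any integral $\lambda$. The unused boxes of the last antidiagonal are accounted for by the identity $\chi_0=1$. At $q=t=1$ the right side equals
$$\Delta(\gamma)=\prod_d\ \prod_{1\le i<j\le d+1}\frac{\gamma^{(d)}_i-\gamma^{(d)}_j+j-i}{j-i}.$$

Treating $q,t,z_1,\dots,z_n$ as independent variables, define Laurent polynomials $H_e$ by
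$$\Omega[sN^1+s^2N^2]=\sum_eH_es^e.$$
Let $\langle\cdot\rangle_a$ be the linear functional $q^it^jz^\gamma\mapsto\Delta(a+\gamma)$. By Lemma 5,
$$f(a)_{w+e}\big|_{q=t=1}=\langle H_e\rangle_a\qquad(0\le e\le g).\tag{9}$$
In this formula, $N^1$ may be replaced by any Laurent polynomial that takes the same value on every layered tableau.

### 4.2. Part (b)

Replace $a$ by $ka$, so that $g\ge k$. Since $a$ is strictly decreasing and positive, $\Delta(ka)>0$, and $\Delta(ka+\gamma)/\Delta(ka)\to1$ for each fixed $\gamma$. Hence $\langle H_e\rangle_{ka}/\Delta(ka)$ tends to the value $H_e(\mathbf 1)$ of $H_e$ with all variables equal to $1$.

Let $D=\delta_n$, and let $\ell\in\{1,\dots,D+1\}$ be the number of boxes of degree $D$. Counting terms gives
$$\rho:=N^1(\mathbf 1)=(\ell-1)(\ell-D),\qquad\varepsilon:=-N^2(\mathbf 1)=\binom D3+\binom{\ell-1}2.$$
Therefore
$$\sum_eH_e(\mathbf 1)s^e=(1+s)^\varepsilon(1-s)^{\varepsilon-\rho}.$$

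For $n\ge7$ we have $D\ge3$. If $\ell\le D$, then $\rho\le0<\varepsilon$. If $\ell=D+1$, then $\rho=D<\binom{D+1}3=\varepsilon$.

In both cases the series is a nonzero polynomial vanishing at $s=1$. So $H_e(\mathbf 1)<0$ for some $e$, and (9) proves (b).

### 4.3. Part (a)

Let $a=k(7,6,5,4,3,2,1)$ with $k\ge2$, and put $K=k+1$. Then $w=32k$ and $g=k$. Write $(x,y,z)=(z_4,z_5,z_6)$ and $\sigma=x/y+y/z+x/z$.

On layered tableaux, $\{z_2,z_3\}=\{q,t\}$ and $\{x,y,z\}=\{q^2,qt,t^2\}$. Hence $N^2=-qt\,x/z$, and $N^1$ simplifies to
$$N^1=\frac{z_2^2}{z_3}+qt\frac{z_3}{x}+(q+t)\Big(\sigma-\frac{h_2}{qt}\Big)-qt\,\frac{x+y}{z_7}.$$

The functional $\langle\cdot\rangle_a$ factors through the substitution $q=t=1$, $z_2=u$, $z_3=u^{-1}$. For a Laurent polynomial $L$ in $x,y,z$,
$$2\,\langle u^cLz_7^{-e}\rangle_a=(K+c)\,\{L\}\binom{K+2-e}3,$$
where $\{\cdot\}$ is linear and
$$\{x^iy^jz^l\}=(K+i-j)(K+j-l)(2K+i-l).$$

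Put $G=2\sigma-6$. The coefficient of $s^2$ in $\Omega[sG]$ is
$$G_2=2\sigma^2+(x/y)^2+(y/z)^2+(x/z)^2-12\sigma+15.$$
After the substitution, $N^1=u^3+u^{-1}x^{-1}+G-(x+y)/z_7$. Thus
$$\begin{aligned}H_2={}&u^6+u^2x^{-1}+u^{-2}x^{-2}+u^3G+u^{-1}x^{-1}G+G_2-x/z\\&-(u^3+u^{-1}x^{-1}+G)(x+y)\,z_7^{-1}+xy\,z_7^{-2}.\end{aligned}$$
The required values are:

| $L$ | $\{L\}$ | $L$ | $\{L\}$ |
|---|---|---|---|
| $1$ | $2K^3$ | $(x+y)/x$ | $4K^3-3K^2-3K+2$ |
| $1/x$ | $2K^3-3K^2+K$ | $G$ | $24K^2-4$ |
| $1/x^2$ | $2K^3-6K^2+4K$ | $G/x$ | $24K^2-24K$ |
| $x/z$ | $2(K+1)^3$ | $G(x+y)$ | $48K^2+24K-12$ |
| $xy$ | $2K^3+3K^2+K$ | $G_2$ | $24K^2+96K-16$ |
| $x+y$ | $4K^3+3K^2-K$ | | |

They give
$$\begin{aligned}2\langle H_2\rangle_a={}&\tbinom{K+2}3(4K^4+69K^3+125K^2-4K-12)\\&-\tbinom{K+1}3(8K^4+56K^3+32K^2-10K-2)+\tbinom K3(2K^4+3K^3+K^2).\end{aligned}$$
By (9),
$$f(a)_{32k+2}\big|_{q=t=1}=-\frac{K(K+1)}6\,\big(K^5-12K^4-144K^3-145K^2+14K+13\big).$$
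For $K\ge20$ we have $12/K+144/K^2+145/K^3<1$, so this is negative. At $K=20$ it equals $-70\cdot70293=-4{,}920{,}510$. ∎

## 5. Proof of Theorem 4

Let $A=\mathbb C[x,y,z]$ and $C=(A^{\otimes n})^{S_n}$. Let $\mathsf A=\Lambda^nA\subset A^{\otimes n}$ be the space of alternants, and let $\mathsf A^m$ be the span of their $m$-fold products. It is a finitely generated graded $C$-module.

Since $J^{m-1}=\mathsf A^{m-1}A^{\otimes n}$, the sign component of $\mathcal H_n^{(m)}$ is $\mathsf A^m/C_+\mathsf A^m$. By Nakayama's lemma, its dimension is the minimal number of generators of $\mathsf A^m$. So it is at least $\dim\mathsf A^m/\mathfrak q\mathsf A^m$ for every maximal ideal $\mathfrak q\subset C$.

**Lemma 6.** *Suppose there is an irreducible $e$-dimensional family of distinct smoothable ideals of colength $n$ in $A$, all with the same associated $0$-cycle. Then the sign multiplicity of $\mathcal H^{(m)}_n$ is at least $\binom{m+e}e$.*

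*Proof.* For an ideal $\mathfrak a$ of colength $n$, consider
$$\delta_{\mathfrak a}:\Lambda^nA\to\Lambda^n(A/\mathfrak a)\cong\mathbb C.$$
This is a map of $\mathfrak{gl}_1\otimes A$-modules. An element $P\in A$ acts on the source by the power sum $\sum_iP(x_i,y_i,z_i)$, and on the target by its trace on $A/\mathfrak a$. The trace depends only on the $0$-cycle, and the power sums generate $C$. So $\delta_{\mathfrak a}$ kills $\mathfrak q\mathsf A$, where $\mathfrak q$ is the maximal ideal of that cycle.

If $\mathfrak a$ is reduced, then $\delta_{\mathfrak a}$ is proportional to evaluation at a point of $(\mathbb C^3)^n$. Hence $\delta_{\mathfrak a}^m:\operatorname{Sym}^m\mathsf A\to\mathbb C$ factors through $\mathsf A^m$. This is a closed condition on the Hilbert scheme, so it holds for every smoothable $\mathfrak a$. Our family therefore gives functionals $\delta_{\mathfrak a}^m$ on $\mathsf A^m/\mathfrak q\mathsf A^m$.

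The Plücker map $\mathfrak a\mapsto[\delta_{\mathfrak a}]\in\mathbb P\big((\mathsf A/\mathfrak q\mathsf A)^*\big)$ is injective. So the closure of its image is a projective variety of dimension $e$. The dimension of the span of the $\delta_{\mathfrak a}^m$ is the value at $m$ of the Hilbert function of this variety. By Noether normalization, it is at least $\binom{m+e}e$. ∎

Let $\mathcal B$ be the set of the $64$ monomials $x^iy^jz^l$ with $i,j,l\le3$. Exactly $44$ of them have degree at least $4$. For $g_1,g_2,g_3$ in the span of these $44$ monomials, put
$$\mathfrak a_g=(x^4-g_1,\ y^4-g_2,\ z^4-g_3)+(x,y,z)^{10}.$$

For $g$ in a Zariski neighbourhood of $0\in\mathbb C^{132}$, the quartic initial forms of the first three generators form a regular sequence. These three generators then define, at the origin, a local complete intersection of length $64$ in which $(x,y,z)^{10}$ vanishes. Thus $\mathfrak a_g$ has colength $64$. It is smoothable, because it is the special fibre of a finite flat germ $(\mathbb C^3,0)\to(\mathbb C^3,0)$, whose general fibre is reduced.

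After shrinking the neighbourhood, $\mathcal B$ is a basis of $A/\mathfrak a_g$, as it is for $g=0$. Hence $\mathfrak a_g$ determines $g$. For $n=64$, this gives a family of dimension $132\ge2n+2$.

For $n=64+n'$ with $n'\ge1$, take the disjoint union with the schemes defined by
$$\Big((x-1)^{n'},\quad y-\sum_{i=1}^{n'-1}c_i(x-1)^i,\quad z-\sum_{i=1}^{n'-1}c'_i(x-1)^i\Big).$$
These lie on smooth curves, so they are smoothable, and they are all supported at $(1,0,0)$. The resulting family has dimension $132+2(n'-1)=2n+2$. Lemma 6 completes the proof. ∎
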